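\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\Rot}{\mathrm{Rot}}

\begin{document}

\title[Generic K\"ahler metrics and smooth geodesics]
{Generic K\"ahler metrics are not joined by smooth geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Space of K\"ahler potentials, geodesic, complex Monge--Amp\`ere equation, Baire category}
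\subjclass[2020]{32Q15, 32W20, 58B20}

\maketitle

\begin{abstract}
Donaldson asked whether any two cohomologous K\"ahler metrics on a compact manifold are joined by a smooth geodesic, and Lempert and Vivas found pairs which are not. We prove that on every compact K\"ahler manifold other than the projective line a generic pair is not. On the projective line, a non-empty open set of pairs is joined by smooth geodesics.
\end{abstract}

\section{Introduction}

Donaldson \cite{Donaldson} asked whether any two K\"ahler metrics in the same class are joined by a smooth geodesic. Here is the precise question. Let $(X,\omega)$ be a connected compact K\"ahler manifold of complex dimension $n\geq 1$, and let
\[ \HH:=\{\varphi\in C^\infty(X,\R)\mid \omega+i\partial\bar\partial\varphi>0\} \]
with the $C^\infty$-topology. A curve $u_t\in\HH$ $(0\leq t\leq 1)$ is a geodesic of Mabuchi's metric \cite{Mabuchi,Semmes,Donaldson} if
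\begin{equation}\label{eq:geodesic}
 \ddot u-|\partial\dot u|^2_{\omega+i\partial\bar\partial u}=0 .
\end{equation}
It is called smooth if $u\in C^\infty([0,1]\times X)$. Given $\varphi_0,\varphi_1\in\HH$, is there a smooth geodesic with $u_0=\varphi_0$ and $u_1=\varphi_1$?

Chen \cite{Chen} constructed a weak solution, and Chu--Tosatti--Weinkove \cite{CTW} proved that it is $C^{1,1}$. Lempert--Vivas \cite{LV} gave the first negative answer, using a holomorphic involution with an isolated fixed point; see also Darvas--Lempert \cite{DL}. Darvas \cite{Darvas} found counterexamples on every $X$, and showed for $X\neq\CP^1$ that they fill a non-empty open set of pairs. In the other direction, Chen--Feldman--Hu \cite{CFH} proved that for each finite $k$ sufficiently close potentials are joined by a $C^k$ geodesic. Hu \cite{Hu} constructed geodesics with smooth endpoints which are highly regular but not smooth. For the initial value problem, Rubinstein--Zelditch \cite{RZ} showed that a dense set of data has no smooth solution.

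These results do not tell how large the set of pairs with a positive answer is. For instance they allow it to contain an open set. We show that it is negligible, with exactly one exception.

\begin{theorem}\label{thm:intro}
Suppose that $X$ is not biholomorphic to $\CP^1$. For every $\varphi_0\in\HH$, the set of $\varphi_1$ joined to $\varphi_0$ by a smooth geodesic is of first category in $\HH$. The set of pairs joined by a smooth geodesic is of first category in $\HH\times\HH$.
\end{theorem}

\begin{theorem}\label{thm:line}
If $X=\CP^1$, the set of pairs joined by a smooth geodesic has non-empty interior in $\HH\times\HH$.
\end{theorem}

Theorem \ref{thm:main} below is a sharper form of Theorem \ref{thm:intro}. To our knowledge the conclusion of Theorem \ref{thm:intro} was not known for any $X$.

\begin{remark}
Since $\HH$ is a Baire space, Theorem \ref{thm:intro} shows that the pairs with no smooth geodesic are dense. Combined with \cite{CFH}, it shows that the phenomenon of \cite{Hu} is the typical one: for every $k$, a generic $\varphi_1$ close to $\varphi_0$ is joined to $\varphi_0$ by a geodesic which is $C^k$ but not $C^\infty$. We do not know whether the sets in Theorem \ref{thm:intro} are nowhere dense.
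\end{remark}

The following heuristic count lies behind Theorem \ref{thm:intro}. The linearization of (\ref{eq:geodesic}) is the Laplace equation on a family of strips, one for each orbit of the Hamiltonian flow of $\dot u_0$. It is solved by averaging the boundary data along this flow with a weight of size $e^{-\pi|s|}$. If the flow expands at a rate $\lambda>0$ somewhere, the average should have only about $\pi/\lambda$ derivatives. So, among smooth functions, the linearized problem has no kernel and infinitely many obstructions. Its virtual dimension is $-\infty$, and one expects no solution for generic data.

\section{Persistent geodesics}

\subsection{Definitions}
After replacing $\omega$ by $\omega+i\partial\bar\partial\varphi_0$ we may assume $\varphi_0=0$, and we do so until Section \ref{sec:line}. For a real function $u$ on $[0,1]\times X$ we write $u_t=u(t,\cdot)$ and
\[ \omega_t:=\omega+i\partial\bar\partial u_t=i g_{j\bar k}\,dz^j\wedge d\bar z^k .\]
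If $\omega_t>0$ for all $t$, we set
\[ G(u):=\ddot u-g^{j\bar k}\dot u_j\dot u_{\bar k}. \]
For $m\geq 4$, a \emph{$C^m$ geodesic to $\varphi$} is a function $u\in C^m([0,1]\times X)$ with $\omega_t>0$, $G(u)=0$, $u_0=0$ and $u_1=\varphi$. There is at most one (Lemma \ref{lem:max}). We denote it by $u_\varphi$, and its initial velocity by $h_\varphi:=\dot u_\varphi(0,\cdot)$.

Fix a finite atlas to define $C^m$-norms. For integers $m\geq 4$ and $b\geq 1$, let $E(m,b)$ be the set of $\varphi\in\HH$ having a $C^m$ geodesic with
\[ \norm{u_\varphi}_{C^{m,1}}\leq b,\qquad \omega_t\geq b^{-1}\omega\quad(0\leq t\leq 1). \]
It is closed in $\HH$ by the Arzel\`a--Ascoli theorem. By uniqueness, the set of endpoints of smooth geodesics from $0$ is
\begin{equation}\label{eq:S}
 \mathcal S=\bigcap_m\bigcup_b E(m,b).
\end{equation}

\begin{definition}
A potential $\varphi$ is \emph{persistent} if for every $m$ it is an interior point of $E(m,b)$ for some $b$. We denote the set of persistent potentials by $\mathcal P$. Thus $\mathcal P\subset\mathcal S$.
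\end{definition}

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
(a) $\mathcal S\setminus\mathcal P$ is of first category in $\HH$.

\noindent
(b) If $X$ is not biholomorphic to $\CP^1$, then $\mathcal P$ is nowhere dense in $\HH$.
\end{theorem}

Part (a) is immediate. Indeed $\mathcal S\setminus\mathcal P$ is contained in the union of the boundaries of the closed sets $E(m,b)$, and each of these boundaries is nowhere dense. Part (b) is proved in Section \ref{sec:proof}.

\subsection{Ideas of the proof}
We do not use a Fredholm theory for (\ref{eq:geodesic}). Instead we establish the following three facts.

\noindent
(i) At a persistent $\varphi$, the linearized equation has a smooth solution for all smooth boundary data. This comes from the maximum principle and interpolation.

\noindent
(ii) Fact (i) forbids exponential expansion near a closed orbit of the Hamiltonian flow of $h_\varphi$. When $n=1$ it forbids a saddle of $h_\varphi$.

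\noindent
(iii) Up to symplectomorphisms, a variation of $\varphi$ moves $h_\varphi$ in a dense set of directions. When $n\geq 2$ this is enough to create an expanding closed orbit.

The principle that persistence restricts expansion rates is familiar from Ma\~n\'e's theorem on invariant manifolds \cite{Mane}. The obstructions in \cite{LV,Darvas,Hu} come from the jets of the endpoints at a critical point. The obstruction in (ii) is an integral along a whole orbit, and it is present however slow the expansion is.

\textbf{Organization of the paper:}
Section \ref{sec:prelim} collects known facts on geodesics. Section \ref{sec:linear} proves (i) and the first half of (iii), and Section \ref{sec:hyperbolic} proves (ii). Section \ref{sec:closed} contains the perturbation theory of closed orbits. Theorems \ref{thm:main} and \ref{thm:intro} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:line} in Section \ref{sec:line}.

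\section{Some preliminaries}\label{sec:prelim}

The first two subsections go back to Semmes \cite{Semmes} and Donaldson \cite{Donaldson}. We include proofs to fix the constants.

\subsection{The linearized equation}
Let $u\in C^4([0,1]\times X)$ satisfy $\omega_t>0$. For the moment $u$ need not be a geodesic. Set
\[ a=a^j\frac{\partial}{\partial z^j},\qquad a^j:=-\tfrac12 g^{j\bar k}\dot u_{\bar k},\qquad Y_t:=a+\bar a,\qquad Z_t:=i(a-\bar a). \]
Then $\iota_{Z_t}\omega_t=\frac12 d\dot u_t$, $d\iota_{Y_t}\omega_t=-i\partial\bar\partial\dot u_t$ and $Y_t\dot u_t=-g^{j\bar k}\dot u_j\dot u_{\bar k}$. Hence the flow $\Phi_t$ of $Y_t$, with $\Phi_0=\mathrm{id}$, satisfies
\begin{equation}\label{eq:transport}
 \Phi_t^*\omega_t=\omega_0,\qquad \frac{d}{dt}(\dot u_t\circ\Phi_t)=G(u)_t\circ\Phi_t .
\end{equation}
For a function $f$ on $X$, define its Hamiltonian vector field $Z[f]$ by $\iota_{Z[f]}\omega_0=\frac12df$. Then $\Phi_t^*Z_t=Z[\dot u_t\circ\Phi_t]$.

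\begin{lemma}\label{lem:linearization}
$G$ is pointwise concave in $u$, and its linearization at $u$ is
\[ L_uv=(\partial_t+Y_t)^2v+Z_t^2v+\mathrm{Re}\bigl(g^{j\bar k}G(u)_{\bar k}\,v_j\bigr). \]
\end{lemma}

\begin{proof}
We have
\[ G(u)=\ddot u+2a^j\dot u_j+2\bar a^k\dot u_{\bar k}+4a^j\bar a^kg_{j\bar k}, \]
and our $a$ minimizes the right-hand side among all $(1,0)$-vectors. So $G$ is a minimum of affine functions, and it may be differentiated with $a$ held fixed. With $V:=\frac12\partial_t+a$ this gives
\[ L_uv=\ddot v+2a^j\dot v_j+2\bar a^k\dot v_{\bar k}+4a^j\bar a^kv_{j\bar k}=4\bar VVv-4(\bar Va^j)v_j . \]
Apply $\bar V$ to the identity $2g_{j\bar l}a^j+\dot u_{\bar l}=0$. Using $\partial_{\bar k}g_{j\bar l}=\partial_{\bar l}g_{j\bar k}$ we get $4g_{j\bar l}\bar Va^j=-G(u)_{\bar l}$. Finally, for real $v$,
\[ 4\,\mathrm{Re}\,\bar VVv=(V+\bar V)^2v-(V-\bar V)^2v=(\partial_t+Y_t)^2v+Z_t^2v .\qedhere \]
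\end{proof}

\subsection{The Poisson operator}
Now let $u=u_\varphi$ be a geodesic. Put $h:=h_\varphi$ and $Z:=Z[h]$, and let $\Theta_s$ be the flow of $Z$. By (\ref{eq:transport}), $\dot u_t\circ\Phi_t=h$. For $v\in C^2([0,1]\times X)$ put $w(t,x):=v(t,\Phi_tx)$. Lemma \ref{lem:linearization} becomes
\begin{equation}\label{eq:laplace}
 (L_uv)(t,\Phi_tx)=(\partial_t^2+Z^2)w(t,x).
\end{equation}
In other words, $L_u$ is the Laplacian $\partial_t^2+\partial_s^2$ on each strip
\[ [0,1]\times\R\ni(t,s)\longmapsto(t,\Phi_t\Theta_sx). \]
These strips cover $[0,1]\times X$. For $\psi\in C^\infty(X)$, define $P_\varphi\psi$ on $[0,1]\times X$ by the values $0$ at $t=0$ and $\psi$ at $t=1$, and for $0<t<1$ by
\begin{equation}\label{eq:poisson}
 (P_\varphi\psi)(t,\Phi_tx):=\int_\R\frac{\sin\pi t}{2(\cosh\pi s+\cos\pi t)}\,\psi(\Phi_1\Theta_sx)\,ds .
\end{equation}
On every strip this is the bounded harmonic function with the given boundary values.

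\begin{lemma}\label{lem:max}
(i) If $v\in C^2([0,1]\times X)$, $v_0=0$ and $v_1=\psi$, then
\[ \sup|v-P_\varphi\psi|\leq\tfrac18\sup|L_uv| . \]
(ii) If $u$ and $u'$ are geodesics to $\varphi$ and $\varphi'$, then $\sup|u'-u|\leq\sup|\varphi'-\varphi|$.
\end{lemma}

\begin{proof}
The maximum principle holds for bounded subharmonic functions on a strip. For (i), apply it to $\pm(v-P_\varphi\psi)-\frac12t(1-t)\sup|L_uv|$. For (ii), concavity gives $L_u(u'-u)\geq G(u')-G(u)=0$. Hence $u'-u\leq\sup|\varphi'-\varphi|$, and we can exchange $u$ and $u'$.
\end{proof}

\subsection{Critical points of the initial velocity}
The relation between the critical points of $\varphi$ and $h_\varphi$ was studied by Darvas \cite{Darvas}. We need only the following.

\begin{lemma}\label{lem:morse}
If $\varphi\in\mathcal S$ is a Morse function, then so is $h_\varphi$.
\end{lemma}

\begin{proof}
Let $dh(p)=0$. From $\dot u_t\circ\Phi_t=h$ we get $d\dot u_t(\Phi_tp)=0$, so $Y_t(\Phi_tp)=0$ and $\Phi_tp=p$. Integrating $d\dot u_t(p)=0$ in $t$ gives $d\varphi(p)=0$.

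Let $\xi$ be in the kernel of $\Hess h(p)$. Then $\xi_t:=d\Phi_t(\xi)$ is in the kernel of $\Hess\dot u_t(p)$, which is also the kernel of the linearization of $Y_t$ at $p$. Hence $\dot\xi_t=0$ and $\xi_t=\xi$. Integrating again, $\xi$ is in the kernel of $\Hess\varphi(p)$. Therefore $\xi=0$.
\end{proof}

\section{Linear theory}\label{sec:linear}

Throughout this section $r\geq 3$, $m=3r$, and $\mathcal U$ is an open subset of $\HH$ contained in $E(m,b)$. We use the interpolation inequality
\begin{equation}\label{eq:interp}
 \norm{v}_{C^l}\leq C\norm{v}_{C^0}^{1-l/m}\norm{v}_{C^m}^{l/m}\qquad(0\leq l\leq m)
\end{equation}
on $[0,1]\times X$.

\subsection{The geodesic depends differentiably on its endpoint}

\begin{proposition}\label{prop:diff}
The map $\mathcal U\ni\varphi\mapsto u_\varphi\in C^r([0,1]\times X)$ is continuous, and it is $C^1$ on every finite dimensional affine slice of $\mathcal U$. Its derivative at $\varphi$ in the direction $\psi\in C^\infty(X)$ is $P_\varphi\psi$. In particular $P_\varphi\psi\in C^r([0,1]\times X)$.
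\end{proposition}

\begin{proof}
Continuity follows from Lemma \ref{lem:max} (ii) and (\ref{eq:interp}).

Suppose that the segment from $\varphi$ to $\varphi+\varepsilon\psi$ lies in $\mathcal U$, where $0<|\varepsilon|\leq 1$. Constants below depend only on $m$, $b$ and $\sup|\psi|$. Set $v:=u_{\varphi+\varepsilon\psi}-u_\varphi$. We have $\norm{v}_{C^0}\leq C|\varepsilon|$ and $\norm{v}_{C^m}\leq 2b$, so
\[ \norm{v}_{C^2}\leq C|\varepsilon|^{1-2/m}. \]
On the segment between the two geodesics we have $\omega_t\geq b^{-1}\omega$ and a uniform $C^2$ bound. Since $G$ vanishes at both ends, Taylor's formula gives $|L_{u_\varphi}v|\leq C\norm{v}_{C^2}^2$. By Lemma \ref{lem:max} (i), the difference quotient $D_\varepsilon:=v/\varepsilon$ satisfies
\[ \norm{D_\varepsilon-P_\varphi\psi}_{C^0}\leq C|\varepsilon|^{1-4/m},\qquad \norm{D_\varepsilon}_{C^m}\leq 2b/|\varepsilon| . \]
Apply (\ref{eq:interp}) with $l=r=m/3$ to $D_\varepsilon-D_{\varepsilon/2}$:
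\[ \norm{D_\varepsilon-D_{\varepsilon/2}}_{C^r}\leq C|\varepsilon|^{\frac23(1-\frac4m)-\frac13}=C|\varepsilon|^\beta,\qquad\beta:=\frac{m-8}{3m}>0 . \]
Summing over $\varepsilon,\varepsilon/2,\varepsilon/4,\dots$ we obtain $P_\varphi\psi\in C^r$ and
\[ \norm{D_\varepsilon-P_\varphi\psi}_{C^r}\leq C|\varepsilon|^\beta . \]
So the directional derivative exists. As a function of $\varphi$ it is a locally uniform limit of the continuous maps $D_\varepsilon$, hence continuous. This gives the $C^1$ statement.
\end{proof}

\subsection{Variations of the initial velocity}
Set
\begin{equation}\label{eq:kernel}
 \kappa(s):=\frac{\pi}{2(\cosh\pi s+1)}=\frac{\pi e^{-\pi s}}{(1+e^{-\pi s})^2},\qquad
 (A_\varphi f)(x):=\int_\R\kappa(s)f(\Theta_sx)\,ds .
\end{equation}

\begin{corollary}\label{cor:velocity}
Let $\varphi\in\mathcal U$.

\noindent
(i) The derivative of $\varphi\mapsto h_\varphi\in C^{r-1}(X)$ in the direction $\psi$ is
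\[ N_\varphi\psi:=A_\varphi(\psi\circ\Phi_1). \]
In particular this function belongs to $C^{r-1}(X)$.

\noindent
(ii) If $r\geq 6$, the space $\{N_\varphi\psi+Zg\mid\psi,g\in C^\infty(X)\}$ is dense in $C^4(X)$.
\end{corollary}

\begin{proof}
Put $w(t,x):=(P_\varphi\psi)(t,\Phi_tx)$. It is $C^r$, because $\Phi$ is $C^{m-2}$. Since $P_\varphi\psi$ vanishes at $t=0$, the derivative of $h_\varphi$ is $\partial_tw(0,\cdot)$. Dividing (\ref{eq:poisson}) by $t$ and letting $t\to 0$ gives (i).

For (ii), we have $\partial_t^2w=-Z^2w$, $w(0,\cdot)=0$ and $w(1,\cdot)=\psi\circ\Phi_1$. Taylor's formula in $t$ gives
\[ \psi\circ\Phi_1=N_\varphi\psi-Z(Z\eta),\qquad \eta:=\int_0^1(1-t)\,w(t,\cdot)\,dt\in C^r(X). \]
We can approximate $-Z\eta$ in $C^5$ by smooth functions $g$. So the $C^4$-closure of our space contains every $\psi\circ\Phi_1$. These functions are dense in $C^4(X)$, since $\Phi_1$ is a $C^4$ diffeomorphism.
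\end{proof}

\section{Non-existence of expanding orbits}\label{sec:hyperbolic}

A \emph{closed orbit} of a Hamiltonian is a non-constant periodic orbit of its flow, taken with its minimal period $T$. Its \emph{multipliers} are the $2n-2$ eigenvalues of the linearized return map within the energy level. They are eigenvalues of the derivative of the time-$T$ map, and the set of multipliers is invariant under $\mu\mapsto\mu^{-1}$.

\begin{proposition}\label{prop:nohyp}
Let $\varphi\in\mathcal P$.

\noindent
(i) All multipliers of all closed orbits of $h_\varphi$ have modulus one.

\noindent
(ii) If $n=1$, then $h_\varphi$ has no non-degenerate saddle point.
\end{proposition}

\begin{proof}
Here $u_\varphi$, $\Phi$ and $\Theta$ are smooth. Corollary \ref{cor:velocity} (i) applies for every $r$, so
\begin{equation}\label{eq:smooth}
 A_\varphi f\in C^\infty(X)\quad\text{for all }f\in C^\infty(X).
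\end{equation}

Let $\gamma$ be a closed orbit or a fixed point of $\Theta$. Suppose that $y\notin\gamma$ and that $\Theta_sy$ approaches $\gamma$ as $s\to-\infty$. For $f\in C^\infty_c(X\setminus\gamma)$ set
\[ \mu_y(f):=\int_\R e^{-\pi s}f(\Theta_sy)\,ds . \]
The integrand vanishes for $s\ll0$. Thus $\mu_y$ is a non-zero Radon measure on $X\setminus\gamma$, carried by the orbit of $y$. Measures belonging to distinct orbits are mutually singular, and hence linearly independent as functionals on $C_c^\infty(X\setminus\gamma)$. By (\ref{eq:kernel}) and dominated convergence,
\begin{equation}\label{eq:asymptotic}
 e^{\pi\sigma}(A_\varphi f)(\Theta_{-\sigma}y)=\int_\R e^{\pi\sigma}\kappa(s+\sigma)f(\Theta_sy)\,ds\longrightarrow\pi\mu_y(f)\qquad(\sigma\to+\infty).
\end{equation}

(i) Suppose that a closed orbit $\gamma$ of period $T$ has a multiplier of modulus $\neq1$. Fix $p\in\gamma$. Then $d\Theta_T(p)$ has an eigenvalue of modulus $>1$. By the strong unstable manifold theorem \cite{HPS}, there are a submanifold $W\ni p$ of positive dimension and $\lambda>0$ such that
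\[ \mathrm{dist}(\Theta_{-jT}y,p)=O(e^{-\lambda jT})\qquad(y\in W,\ j\to+\infty). \]
Clearly $W\cap\gamma=\{p\}$. If $y$ and $\Theta_\sigma y$ both lie in $W$, then $\Theta_\sigma p=p$, so $\sigma\in T\mathbb Z$. Thus each orbit meets $W$ in a countable set, and $W$ meets infinitely many orbits. Therefore the functionals $\mu_y$ $(y\in W\setminus\{p\})$ span an infinite dimensional space.

Choose an integer $l$ with $l\lambda>\pi$. By (\ref{eq:smooth}), the $l$-jet of $A_\varphi f$ at $p$ is defined, and it vanishes for $f$ in a subspace of finite codimension of $C_c^\infty(X\setminus\gamma)$. For such $f$ and all $y\in W\setminus\{p\}$,
\[ (A_\varphi f)(\Theta_{-jT}y)=O(e^{-l\lambda jT}), \]
and (\ref{eq:asymptotic}) gives $\mu_y(f)=0$. So the $\mu_y$ span a finite dimensional space, a contradiction.

(ii) At a non-degenerate saddle $p$, the linearization of $Z$ has eigenvalues $\pm\lambda$ with $\lambda>0$. Let $x$ be a smooth coordinate on the local unstable curve with $x(p)=0$. Take points $y_+$ and $y_-$ on its two branches. They lie on different orbits, and
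\[ x(\Theta_{-\sigma}y_\pm)\sim c_\pm e^{-\lambda\sigma},\qquad c_\pm\neq0 . \]
Choose $f\in C_c^\infty(X\setminus\{p\})$ with $\mu_{y_+}(f)=1$ and $\mu_{y_-}(f)=0$. The restriction of $A_\varphi f$ to the curve is a smooth function of $x$. By (\ref{eq:asymptotic}) for $y_+$, it is not flat at $0$, and its first non-zero Taylor term has degree $\pi/\lambda$. Then the limit in (\ref{eq:asymptotic}) is non-zero for $y_-$ as well. This contradicts $\mu_{y_-}(f)=0$.
\end{proof}

\section{Perturbation of closed orbits}\label{sec:closed}

In this section $n\geq2$ and $d:=n-1$.

\subsection{Return maps}\label{subsec:return}
Let $F\in C^4(X)$, let $\gamma$ be a closed orbit of $F$, and let $p\in\gamma$. Choose smooth Darboux coordinates $(\tau,e,y)\in\R\times\R\times\R^{2d}$ centred at $p$ such that $\tau$ increases along $\gamma$ at $p$. Equivalently, $\partial_eF(p)$ is non-zero and has the appropriate sign. We take the chart so small that it meets $\gamma$ in a single arc.

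For $F'$ near $F$ in $C^4(X)$, the set $\{\tau=0,\ F'=F(p)\}$ is locally a graph over the $y$-space, and $\omega$ restricts on it to the standard form in $y$. So the first return map of the flow of $F'$ is a symplectic map $R[F']$, defined on a fixed ball around $0\in\R^{2d}$. By the differentiable dependence of flows on parameters, $R[F'](y)$ is a $C^3$ function of $(F',y)$. In particular
\[ \mathcal J(F'):=\bigl(R[F'](0),\,dR[F'](0)\bigr)\in\R^{2d}\times\Sp(2d) \]
is a $C^1$ map. The next lemma is standard; see Robinson \cite{Robinson} and Takens \cite{Takens}.

\begin{lemma}\label{lem:jet}
The derivative of $\mathcal J$ at $F$ is surjective.
\end{lemma}

\begin{proof}
Near $p$ the level set of $F$ is a graph $e=K(\tau,y)$. Parametrized by $\tau$, the orbits on it are those of the time-dependent Hamiltonian $K$, up to sign. Perturb $F$ in the direction $\beta(\tau)f(y)\chi(e,y)$. Here $f$ is a polynomial of degree $\leq2$, $\chi$ is a cut-off function equal to $1$ near $0$, and $\beta\geq0$ is supported in $(0,\delta)$ with integral $1$. The first variation of $K$ is $-\beta f/\partial_eF$.

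As $\delta\to0$, the first variation of $\mathcal J$ converges to the one obtained by precomposing $R[F]$ with the Hamiltonian flow of $\pm f/\partial_eF|_{\tau=0,\,e=K}$. This function has an arbitrary $2$-jet at $y=0$. So the $1$-jet of its Hamiltonian vector field is an arbitrary element of $\R^{2d}\oplus\mathfrak{sp}(2d)$, and the limiting linear map is surjective. Hence the map is surjective for small $\delta$.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $\mathcal U\subset E(24,b)$ be open in $\HH$, let $\varphi\in\mathcal U$, and let $\gamma$ be a closed orbit of $F=h_\varphi$. Put $M_\gamma:=dR[F](0)$. There are an open neighborhood $\mathcal V$ of $M_\gamma$ in $\Sp(2d)$ and, for $M\in\mathcal V$, potentials $\varphi_M\in\mathcal U$ and smooth symplectomorphisms $\sigma_M$ of $(X,\omega)$, such that
\[ R_M:=R[h_{\varphi_M}\circ\sigma_M] \]
satisfies $R_M(0)=0$ and $dR_M(0)=M$. The map $M\mapsto R_M$ is continuous in the $C^1$-topology.
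\end{proposition}

\begin{proof}
We use Section \ref{sec:linear} with $r=8$. By Lemma \ref{lem:jet} and Corollary \ref{cor:velocity} (ii), there are smooth functions $\psi_i,g_i$ $(1\leq i\leq l)$ such that the vectors
\[ d\mathcal J_F(N_\varphi\psi_i+Zg_i) \]
form a basis of the tangent space of $\R^{2d}\times\Sp(2d)$ at $(0,M_\gamma)$. For small $c\in\R^l$, let $\sigma_c$ be the time-one map of $-Z[\sum c_ig_i]$ and put
\[ F_c:=h_{\varphi+\sum c_i\psi_i}\circ\sigma_c . \]
By Proposition \ref{prop:diff}, $c\mapsto h_{\varphi+\sum c_i\psi_i}$ is $C^1$ with values in $C^7(X)$. Hence $c\mapsto F_c$ is $C^1$ with values in $C^4(X)$. Since $-Z[g_i]h_\varphi=Zg_i$, its partial derivatives at $0$ are $N_\varphi\psi_i+Zg_i$. So $c\mapsto\mathcal J(F_c)$ is a local diffeomorphism at $0$. Let $c(M)$ be the preimage of $(0,M)$, and take $\varphi_M=\varphi+\sum c_i(M)\psi_i$ and $\sigma_M=\sigma_{c(M)}$.
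\end{proof}

\subsection{A bifurcation lemma}
When a multiplier passes through a root of unity, new periodic points appear, and some of them are not elliptic. For generic families this is classical \cite{Meyer}. We need a version with no assumption on higher derivatives.

We use the following fact \cite[Section 3]{AM}. \emph{An isolated critical point of a $C^1$ function of two variables is either a strict local extremum, and then the gradient has index $1$ there, or the gradient has index $\leq0$ there.}

\begin{lemma}\label{lem:bif}
Let $\mathcal V\subset\Sp(2d)$ be a non-empty open set of matrices whose eigenvalues have modulus one and are different from $1$. Let $R_M$ $(M\in\mathcal V)$ be symplectic maps defined on a ball $B$ around $0$ and continuous in $M$ in the $C^1$-topology, with $R_M(0)=0$ and $dR_M(0)=M$. Then some $R_M$ has a periodic orbit in $B$, of minimal period $q$ say, whose points $y$ satisfy
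\[ \det\bigl(I-dR_M^q(y)\bigr)\leq0 . \]
\end{lemma}

\begin{proof}
Suppose not. Matrices with simple eigenvalues are dense in $\Sp(2d)$. So, after a linear symplectic change of coordinates, $\mathcal V$ contains a sum of plane rotations $\Rot(\theta_1)\oplus\dots\oplus\Rot(\theta_d)$. Changing the angles slightly, we may assume that $\theta_j/\pi$ is irrational for $j\geq2$, and that $\theta_1=\theta_*:=2\pi p/q$ with $q$ prime and $q\nmid p$. For $\theta$ near $\theta_*$ put
\[ M(\theta):=\Rot(\theta)\oplus\Rot(\theta_2)\oplus\dots\oplus\Rot(\theta_d),\qquad Q_\theta:=R_{M(\theta)}^{\,q}. \]
We work in a small neighborhood of $0$, independent of $\theta$. There $0$ is the only fixed point of $R_{M(\theta)}$. So every non-zero fixed point $y$ of $Q_\theta$ has minimal period $q$, and by assumption $\det(I-dQ_\theta(y))>0$.

\textbf{Step 1}: Reduction to a function of two variables.
We have $\det(I+dQ_\theta)>0$ near $0$. Therefore $Q_\theta$ has a $C^2$ generating function $S_\theta$, continuous in $\theta$ in the $C^2$-topology:
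\[ Q_\theta(y)-y=J\,\nabla S_\theta\Bigl(\frac{y+Q_\theta(y)}2\Bigr),\qquad J:=\Rot(\tfrac\pi2)\oplus\dots\oplus\Rot(\tfrac\pi2). \]
The critical points of $S_\theta$ are the fixed points of $Q_\theta$. At such a point,
\[ dQ_\theta-I=\tfrac12J\,(\Hess S_\theta)(dQ_\theta+I). \]
Hence $\det\Hess S_\theta>0$ at all non-zero critical points, and
\[ \Hess S_\theta(0)=2\tan\frac{q\theta}2\,I_2\ \oplus\ \bigoplus_{j\geq2}2\tan\frac{q\theta_j}2\,I_2 . \]
Write $y=(x,z)\in\R^2\times\R^{2d-2}$. The block $\partial_z^2S_\theta$ has positive determinant near $0$. Solve $\partial_zS_\theta=0$ as $z=z_\theta(x)$, and put $s_\theta(x):=S_\theta(x,z_\theta(x))$. This is a $C^2$ function, continuous in $\theta$ in the $C^2$-topology, whose Hessian is the Schur complement of $\partial_z^2S_\theta$. So its non-zero critical points are non-degenerate of index $+1$, and
\[ \nabla s_\theta(0)=0,\qquad\Hess s_\theta(0)=2\tan(q\theta/2)\,I_2 . \]
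The last expression changes sign at $\theta_*$.

\textbf{Step 2}: The origin is an isolated critical point of $s_{\theta_*}$.
The non-zero critical points of $s_{\theta_*}$ are non-degenerate, hence countable. Choose a small closed disc $D$ centred at $0$ with none of them on $\partial D$, and let $k$ be the degree of $\nabla s_{\theta_*}$ on $\partial D$. For $\theta\neq\theta_*$ near $\theta_*$, all critical points of $s_\theta$ in $D$ are non-degenerate of index $+1$, so there are exactly $k$ of them. Any finite set of non-zero critical points of $s_{\theta_*}$ persists for $\theta$ near $\theta_*$. Hence $s_{\theta_*}$ has only finitely many critical points in $D$.

\textbf{Step 3}: Conclusion.
Shrink $D$ so that $0$ is the only critical point of $s_{\theta_*}$ in $D$, and define $k$ for the new disc. The count in Step 2 gives $k\geq1$. By the fact quoted above, $k=1$ and $0$ is a strict local extremum of $s_{\theta_*}$. Say it is a minimum; the other case is symmetric. Shrinking $D$ again, we may assume $s_{\theta_*}>s_{\theta_*}(0)$ on $\partial D$.

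Take $\theta$ close to $\theta_*$ with $\tan(q\theta/2)<0$. Then $0$ is a strict local maximum of $s_\theta$, and the minimum of $s_\theta$ over $D$ is attained at another interior point. So $s_\theta$ has at least two critical points in $D$. This contradicts $k=1$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:intro}}\label{sec:proof}

It remains to prove Theorem \ref{thm:main} (b). Recall that the Morse functions form an open dense subset of $\HH$.

\textbf{Case 1}: $n=1$.
Since $X$ has positive genus, every Morse function on $X$ has a saddle. By Lemma \ref{lem:morse} and Proposition \ref{prop:nohyp} (ii), $\mathcal P$ contains no Morse function. So $\mathcal P$ is nowhere dense.

\textbf{Case 2}: $n\geq2$.
Suppose that $\mathcal P$ is dense in a non-empty open set $\mathcal U$. Every point of $\mathcal P$ is interior to some $E(24,b)$, so after shrinking $\mathcal U$ we may assume $\mathcal U\subset E(24,b)$.

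\begin{lemma}\label{lem:elliptic}
Let $\varphi\in\mathcal U$, let $\gamma$ be a closed orbit of $h_\varphi$, and let $\mathcal V$ be as in Proposition \ref{prop:realize}. Then the eigenvalues of every $M\in\mathcal V$ have modulus one and are different from $1$. In particular $\det(I-M_\gamma)>0$.
\end{lemma}

\begin{proof}
Suppose that some $M\in\mathcal V$ violates this. If $Mv=v$ with $v\neq0$, compose $M$ with a symplectic matrix near $I$ which multiplies $v$ by $1+\varepsilon$. Thus we may assume that $M$ has an eigenvalue of modulus $\neq1$. This is an open condition, so we may also assume that $1$ is not an eigenvalue of $M$.

The map $R_M=R[h_{\varphi_M}\circ\sigma_M]$ has the non-degenerate fixed point $0$. Choose $\varphi'\in\mathcal P\cap\mathcal U$ close to $\varphi_M$. By Proposition \ref{prop:diff}, $h_{\varphi'}$ is $C^4$-close to $h_{\varphi_M}$. So $R[h_{\varphi'}\circ\sigma_M]$ has a fixed point near $0$, with derivative near $M$. Its image under $\sigma_M$ lies on a closed orbit of $h_{\varphi'}$ with a multiplier of modulus $\neq1$. This contradicts Proposition \ref{prop:nohyp} (i).

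The last assertion follows because the eigenvalues of $M_\gamma$ are $-1$ or come in complex conjugate pairs.
\end{proof}

Choose a Morse function $\varphi\in\mathcal P\cap\mathcal U$. By Lemma \ref{lem:morse}, the smooth function $h_\varphi$ has a non-degenerate minimum. By Weinstein's theorem \cite{Weinstein}, every energy level sufficiently close to such a minimum carries a closed orbit. Fix one, and let $R_M$ $(M\in\mathcal V)$ be the family given by Proposition \ref{prop:realize}.

By Lemma \ref{lem:elliptic}, this family satisfies the hypothesis of Lemma \ref{lem:bif}. So some $R_M$ has a periodic point $y$ of minimal period $q$ with $\det(I-dR_M^q(y))\leq0$. Since $R_M$ is a first return map, $y$ lies on a closed orbit of $h_{\varphi_M}\circ\sigma_M$ whose linearized return map is conjugate to $dR_M^q(y)$. Applying $\sigma_M$, we get a closed orbit $\gamma'$ of $h_{\varphi_M}$ with
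\[ \det(I-M_{\gamma'})\leq0 . \]
But $\varphi_M\in\mathcal U$, so this contradicts Lemma \ref{lem:elliptic}. Theorem \ref{thm:main} is proved.

The first statement of Theorem \ref{thm:intro} follows, since $\mathcal S=(\mathcal S\setminus\mathcal P)\cup\mathcal P$. The set of pairs joined by a smooth geodesic has a description like (\ref{eq:S}), so it is a Borel subset of the Polish space $\HH\times\HH$. All its sections are of first category. By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kechris}, it is itself of first category. \qed

\section{The projective line}\label{sec:line}

We prove Theorem \ref{thm:line}. Both endpoints now vary. The reason for the exception is that a function on $S^2$ can have just two critical points, and then its flow has no expansion. Solomon--Yuval \cite{SY} obtained a related persistence result for geodesics of positive Lagrangian spheres meeting in two points. A Nash--Moser scheme for (\ref{eq:geodesic}) was used in \cite{CFH}.

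\subsection{The implicit function theorem}
We use Hamilton's terminology \cite{Hamilton}. Differential operators, composition, inversion of diffeomorphisms and flows of vector fields are smooth tame maps \cite[Part II]{Hamilton}. We need the following theorem \cite[Theorem III.3.3.1]{Hamilton}.

\emph{Let $\mathcal A(f,v)$ be a smooth tame map between open subsets of tame Fr\'echet spaces, with $\mathcal A(f_0,v_0)=0$. Suppose that near $(f_0,v_0)$ there are smooth tame maps $\mathcal B(f,v)k$, linear in $k$, and $\mathcal Q(f,v)\{k',k\}$, bilinear in $(k',k)$, such that}
\begin{equation}\label{eq:approx}
 D_v\mathcal A(f,v)\,\mathcal B(f,v)k=k+\mathcal Q(f,v)\{\mathcal A(f,v),k\}.
\end{equation}
\emph{Then for every $f$ near $f_0$ there is $v$ near $v_0$ with $\mathcal A(f,v)=0$.}

By scaling and changing the base point, we may assume $\omega=i\partial\bar\partial\log(1+|z|^2)$. The function
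\[ u^0_t:=\log\frac{1+e^t|z|^2}{1+|z|^2} \]
is a smooth geodesic with initial velocity $h^0=|z|^2/(1+|z|^2)$. The Hamiltonian vector field $Z^0$ of $h^0$ with respect to $\omega$ generates rotations of the round sphere. For $f=(\varphi_0,\varphi_1)$ near $(0,u^0_1)$, and small $v\in C^\infty([0,1]\times X)$ vanishing at $t=0,1$, put
\[ u:=u^0+(1-t)\varphi_0+t(\varphi_1-u_1^0)+v,\qquad\mathcal A(f,v):=G(u). \]
Then $D_v\mathcal A=L_u$, and it suffices to verify (\ref{eq:approx}).

\subsection{Two lemmas}

\begin{lemma}\label{lem:tameMorse}
For $h$ near $h^0$ there are a diffeomorphism $\sigma$ and constants $\alpha,\beta$ with $h\circ\sigma=\alpha h^0+\beta$. They are smooth tame functions of $h$, equal to $(\mathrm{id},1,0)$ at $h^0$.
\end{lemma}

\begin{proof}
The function $h$ has exactly two critical points, depending smoothly on $h$. Composing with a M\"obius transformation and an affine map of $\R$, we may assume that $h$ has the same critical points and critical values as $h^0$. Put $h_\tau:=h^0+\tau(h-h^0)$.

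In a coordinate $x\in\R^2$ centred at a critical point, the integral form of Taylor's formula gives
\[ \nabla h_\tau=B_\tau(x)x,\qquad h-h^0=\langle c(x),x\rangle, \]
with $B_\tau$ invertible on a fixed neighborhood of $0$. There we set $\xi_\tau:=-(B_\tau^{\mathsf T})^{-1}c$. Away from the critical points we set $\xi_\tau:=-(h-h^0)\nabla h_\tau/|\nabla h_\tau|^2$. Patch these with a fixed partition of unity. Then $\xi_\tau h_\tau=-(h-h^0)$, so the time-one map $\sigma$ of $\xi_\tau$ satisfies $h\circ\sigma=h^0$. Each step is smooth tame.
\end{proof}

\begin{lemma}\label{lem:tameinverse}
For $\rho\in C^\infty(X)$ near $1$ and $k\in C^\infty([0,1]\times X)$, the problem
\[ \partial_t^2w+(\rho Z^0)^2w=k,\qquad w|_{t=0,1}=0 \]
has a unique smooth solution, and $(\rho,k)\mapsto w$ is smooth tame.
\end{lemma}

\begin{proof}
Let $\Delta\geq0$ be the Laplacian of $\omega$, and put $\norm{k}_l:=\norm{(1+\Delta)^lk}_{L^2([0,1]\times X)}$. Let $T$ be the solution operator for $\rho=1$. Since $Z^0$ is skew-adjoint and commutes with $\Delta$, expansion in the functions $\sin(\pi jt)$ and in spherical harmonics gives
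\[ \norm{(Z^0)^iTk}_l\leq\norm{k}_l\qquad(i=0,1,2). \]
Put
\[ D:=(\rho Z^0)^2-(Z^0)^2=(\rho^2-1)(Z^0)^2+\rho(Z^0\rho)Z^0 . \]
By the Leibniz rule and interpolation, for a function $c$ on $X$ in a bounded set of $C^1(X)$ and any $\varepsilon>0$,
\[ \norm{cg}_l\leq(\sup|c|+\varepsilon)\norm{g}_l+C_{l,\varepsilon}(1+\norm{c}_{C^{2l}})\norm{g}_0 . \]
Hence, for $\rho$ in a $C^2$-neighborhood of $1$ which does not depend on $l$,
\[ \norm{DTk}_0\leq\tfrac12\norm{k}_0,\qquad\norm{DTk}_l\leq\tfrac12\norm{k}_l+C_l\norm{\rho}_{C^{2l+1}}\norm{k}_0 . \]
The first inequality gives uniqueness. The two together show that the series $w=T\sum_{j\geq0}(-DT)^jk$ converges in every norm, and that
\[ \norm{w}_l\leq C_l\bigl(\norm{k}_l+\norm{\rho}_{C^{2l+1}}\norm{k}_0\bigr). \]
The $t$-derivatives of $w$ are estimated from $\partial_t^2w=k-(\rho Z^0)^2w$. So the solution map is tame. Applying the same estimates to differences shows that it is continuous. A continuous tame inverse of a smooth tame family of linear maps is smooth tame \cite[Theorem II.3.1.1]{Hamilton}.
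\end{proof}

\subsection{The approximate inverse}
Let $u$ be near $u^0$, and put $h:=\dot u_0$. With $\sigma,\alpha$ from Lemma \ref{lem:tameMorse}, we have
\[ \sigma^*Z[h]=\rho Z^0,\qquad\rho:=\alpha\,\omega/\sigma^*\omega_0 , \]
because $X$ has real dimension two. The function $\rho$ is near $1$ and is a smooth tame function of $u$. By Lemma \ref{lem:tameinverse}, the problem
\[ (\partial_t^2+Z[h]^2)w(t,x)=k(t,\Phi_tx),\qquad w|_{t=0,1}=0 \]
has a solution which is a smooth tame function of $(u,k)$. Define $\mathcal Bk$ by $(\mathcal Bk)(t,\Phi_tx):=w(t,x)$.

By (\ref{eq:transport}),
\[ \dot u_t\circ\Phi_t=h+\epsilon_t,\qquad\epsilon_t:=\int_0^tG(u)_{t'}\circ\Phi_{t'}\,dt' . \]
So Lemma \ref{lem:linearization} gives
\begin{align*}
 (L_u\mathcal Bk-k)_t\circ\Phi_t
 ={}&Z[\epsilon_t]\,Z[\dot u_t\circ\Phi_t]\,w_t+Z[h]\,Z[\epsilon_t]\,w_t\\
 &+\mathrm{Re}\bigl(g^{j\bar l}G(u)_{\bar l}(\mathcal Bk)_j\bigr)_t\circ\Phi_t .
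\end{align*}
The right-hand side is bilinear in $(G(u),k)$, with smooth tame dependence on $u$. This is (\ref{eq:approx}). Therefore every pair near $(0,u^0_1)$ is joined by a smooth solution of $G(u)=0$ close to $u^0$, and this solution has $\omega_t>0$. Theorem \ref{thm:line} follows. \qed

\begin{thebibliography}{99}

\bibitem{AM}
G. Alessandrini, R. Magnanini,
The index of isolated critical points and solutions of elliptic equations in the plane,
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{19} (1992) 567--589

\bibitem{Chen}
X.X. Chen,
The space of K\"ahler metrics,
J. Differential Geom. \textbf{56} (2000) 189--234

\bibitem{CFH}
X.X. Chen, M. Feldman, J. Hu,
Geodesic convexity of small neighborhood in the space of K\"ahler potentials,
J. Funct. Anal. \textbf{279} (2020)

\bibitem{CTW}
J. Chu, V. Tosatti, B. Weinkove,
On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics,
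Ann. PDE \textbf{3} (2017)

\bibitem{Darvas}
T. Darvas,
Morse theory and geodesics in the space of K\"ahler metrics,
Proc. Amer. Math. Soc. \textbf{142} (2014) 2775--2782

\bibitem{DL}
T. Darvas, L. Lempert,
Weak geodesics in the space of K\"ahler metrics,
Math. Res. Lett. \textbf{19} (2012) 1127--1135

\bibitem{Donaldson}
S.K. Donaldson,
Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics,
Northern California Symplectic Geometry Seminar, Amer. Math. Soc. Transl. Ser. 2, \textbf{196} (1999) 13--33

\bibitem{Hamilton}
R.S. Hamilton,
The inverse function theorem of Nash and Moser,
Bull. Amer. Math. Soc. \textbf{7} (1982) 65--222

\bibitem{HPS}
M.W. Hirsch, C.C. Pugh, M. Shub,
Invariant manifolds,
Lecture Notes in Math. \textbf{583}, Springer-Verlag, Berlin (1977)

\bibitem{Hu}
J. Hu,
An obstacle for higher regularity of geodesics in the space of K\"ahler potentials,
Int. Math. Res. Not. (2021)

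\bibitem{Kechris}
A.S. Kechris,
Classical descriptive set theory,
Springer-Verlag, New York (1995)

\bibitem{LV}
L. Lempert, L. Vivas,
Geodesics in the space of K\"ahler metrics,
Duke Math. J. \textbf{162} (2013) 1369--1381

\bibitem{Mabuchi}
T. Mabuchi,
Some symplectic geometry on compact K\"ahler manifolds. I,
Osaka J. Math. \textbf{24} (1987) 227--252

\bibitem{Mane}
R. Ma\~n\'e,
Persistent manifolds are normally hyperbolic,
Trans. Amer. Math. Soc. \textbf{246} (1978) 261--283

\bibitem{Meyer}
K.R. Meyer,
Generic bifurcation of periodic points,
Trans. Amer. Math. Soc. \textbf{149} (1970) 95--107

\bibitem{Robinson}
R.C. Robinson,
Generic properties of conservative systems,
Amer. J. Math. \textbf{92} (1970) 562--603

\bibitem{RZ}
Y.A. Rubinstein, S. Zelditch,
The Cauchy problem for the homogeneous Monge--Amp\`ere equation, III. Lifespan,
J. Reine Angew. Math. \textbf{724} (2017) 105--143

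\bibitem{Semmes}
S. Semmes,
Complex Monge--Amp\`ere and symplectic manifolds,
Amer. J. Math. \textbf{114} (1992) 495--550

\bibitem{SY}
J.P. Solomon, A.M. Yuval,
Geodesics of positive Lagrangians from special Lagrangians with boundary,
preprint (2020)

\bibitem{Takens}
F. Takens,
Hamiltonian systems: generic properties of closed orbits and local perturbations,
Math. Ann. \textbf{188} (1970) 304--312

\bibitem{Weinstein}
A. Weinstein,
Normal modes for nonlinear Hamiltonian systems,
Invent. Math. \textbf{20} (1973) 47--57

\end{thebibliography}
\end{document}
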